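\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{corollary}[theorem]{\sc Corollary}
\newtheorem*{hypS}{\sc Hypothesis (S$_{\theta,\varepsilon}$)}
\newtheorem*{hypE}{\sc Hypothesis (E)}
\newtheorem*{hypUE}{\sc Hypothesis (UE)}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\bP{\mathbf P}
\def\bE{\mathbf E}
\def\e{\varepsilon}
\def\w{\omega}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cE{\mathcal E}
\def\cF{\mathcal F}
\def\cG{\mathcal G}
\def\cR{\mathcal R}
\def\kD{\mathfrak D}
\DeclareMathOperator{\Es}{Es}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[High-dimensional RWRE at arbitrary disorder]
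{Transience and almost sure functional central limit theorem for high-dimensional random walk in random environment at arbitrary disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study nearest-neighbor random walk in an elliptic i.i.d.\ environment on $\Z^d$ whose mean step distribution is not concentrated on few directions. This includes every elliptic isotropic i.i.d.\ environment once $d$ exceeds an absolute constant. We show that the walk is transient and that its range has a positive density of cut points. Under uniform ellipticity, with any constant, we obtain a law of large numbers and an invariance principle with a nondegenerate limit in almost every environment. Neither a drift nor small disorder is assumed. The key tool bounds the law of the walk restarted at a newly discovered site by a polynomial multiple of the law of a fresh walk.
\end{abstract}

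\maketitle

\section{Introduction and main result}

This paper establishes transience and a quenched invariance principle for random walk in random environment (RWRE) whose mean step is spread over many directions. The walk need not be ballistic, and the disorder can be arbitrarily strong.

We begin with the model. Let $\cE$ be the set of the $2d$ unit vectors of $\Z^d$. An environment $\w=(\w_x)_{x\in\Z^d}$ attaches to each site a probability vector $\w_x=(\pi_{x,x+e})_{e\in\cE}$. These vectors are i.i.d.\ under $\P$, with expectation $\E$. The {\sl quenched} law $P^\w_z$ is that of the Markov chain $(X_n)_{n\ge0}$ with $X_0=z$ and transition probabilities $\pi_{x,y}$. The {\sl averaged} law is $P_z=\E P^\w_z$. The mean step distribution is
\[\bar\pi(e)=\E\,\pi_{0,e},\qquad e\in\cE.\]
Our main assumption involves $\P$ only through $\bar\pi$.

\begin{hypS}
The steps $e\in\cE$ with $\bar\pi(e)\le\e$ have total $\bar\pi$-probability at least $\theta$.
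\end{hypS}

We use two forms of ellipticity.

\begin{hypE}
$\P\{\pi_{0,e}>0\}=1$ for all $e\in\cE$.
\end{hypE}

\begin{hypUE}
There is $\kappa>0$ such that $\P\{\pi_{0,e}\ge\kappa\}=1$ for all $e\in\cE$.
\end{hypUE}

Call $t$ a {\sl cut time}, and $X_t$ a {\sl cut point}, if $\{X_i:i<t\}$ and $\{X_i:i\ge t\}$ are disjoint. Given a velocity $v$, put
\[B_n(t)=n^{-1/2}\bigl(X_{\lfloor nt\rfloor}-\lfloor nt\rfloor v\bigr).\]

\begin{theorem}\label{main}
For every $\theta\in(0,1]$ there is $\e>0$ such that the following holds for every $d$ and every i.i.d.\ environment on $\Z^d$ satisfying {\rm(E)} and {\rm(S$_{\theta,\e}$)}.
\begin{enumerate}
\item[{\rm(a)}] For $\P$-almost every $\w$ the walk is transient. The proportion of cut points among its first $k$ distinct sites has $P_0$-a.s.\ a positive lower limit as $k\to\infty$.
\item[{\rm(b)}] Assume also {\rm(UE)}, with any $\kappa>0$. Then the cut times have positive lower density and $X_n/n\to v$, $P_0$-a.s., for a deterministic $v\in\R^d$. For $\P$-almost every $\w$, the law of $B_n$ under $P^\w_0$ converges weakly on $D_{\R^d}[0,\infty)$ to that of a Brownian motion with a deterministic, positive definite diffusion matrix $\kD$.
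\end{enumerate}
\end{theorem}

Call $\P$ {\sl isotropic} if it is invariant under the symmetries of the lattice. Then $\bar\pi\equiv1/(2d)$, so (S$_{1,\e}$) holds as soon as $2d\ge1/\e$. Since $v$ and $\kD$ inherit the symmetries, we get the following.

\begin{corollary}\label{iso}
There is an absolute constant $d_0$ such that for $d\ge d_0$ the walk in every elliptic isotropic i.i.d.\ environment on $\Z^d$ is transient. If the environment is uniformly elliptic, the quenched invariance principle holds with $v=0$ and $\kD=\sigma^2I$ for some $\sigma>0$.
\end{corollary}

Symmetry plays no role in the proof. For instance, at most $1/\e$ steps have $\bar\pi(e)>\e$, so Theorem \ref{main} covers every elliptic law with $\min_e\bar\pi(e)\ge\theta/(2d)$ once $d$ is large in terms of $\theta$.

The threshold $\e$ does not depend on $\kappa$. As an example, fix $d\ge d_0$, and at each site give probability $1-(2d-1)\kappa$ to one uniformly chosen step and probability $\kappa$ to each of the others. For tiny $\kappa$ this walk follows arrows, falls into cycles, and retraces its old path many times. Corollary \ref{iso} says that it is diffusive nonetheless. Some quantitative ellipticity is needed in part (b), since under (E) alone a single edge can hold the walk for a time with an arbitrarily heavy tail.

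Earlier work on transience and central limit theorems for multidimensional RWRE falls broadly into four groups.

(i) {\sl Ballistic walks} have the regeneration times of Sznitman and Zerner \cite{SZer}. Rassoul-Agha and Sepp\"al\"ainen \cite{RS07}, whose paper is our starting point, proved the quenched invariance principle for non-nestling walks in $d\ge2$. Other ballistic walks are treated in \cite{BS,BerZ,RS09,BSS}. Two recent preprints prove the directional zero--one law \cite{OA1} and derive ballisticity from directional transience \cite{OA2}. These results leave open the behavior of walks with no direction of escape, and so of all isotropic walks.

(ii) {\sl Small perturbations} of simple random walk in $d\ge3$, under symmetry assumptions, were analyzed by Bricmont and Kupiainen \cite{BK}, and later in \cite{BolZ,BB} and, for diffusions, in \cite{SZei}.

(iii) {\sl Special structures} permit strong disorder. Balanced walks are martingales \cite{Law,GZ}, and Dirichlet environments have a time-reversal symmetry that yields transience in $d\ge3$ \cite{Sab}.

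(iv) {\sl Cut points} were brought into the subject by Bolthausen, Sznitman and Zeitouni \cite{BSZ}. They assume that at least five coordinates of the walk ignore the environment, and take the cut points from those coordinates.

Kalikow \cite[Problem 3]{Kal} asked for a proof that every elliptic i.i.d.\ RWRE in $d\ge3$ is transient. Zeitouni \cite[Challenging Problem 4]{Zei} asked for cut points of positive density for non-ballistic walks, without coordinates that ignore the environment. Theorem \ref{main} answers both questions under Hypothesis (S). To our knowledge, transience of all isotropic walks was not known in any dimension. The value of $d_0$ that our proof gives is very large. Kalikow's problem remains open in low dimensions, and for laws whose mean step is concentrated on few directions.

The proof is an induction on scales for the averaged law, in the spirit of Elboim and Sly \cite{ES} on the interchange process and of Elboim and Kozma \cite{EK} on once-reinforced walk. From \cite{EK} we take the idea that growth of the capacity of the range supplies chances to escape the past. Those models are close to simple random walk on short time scales. Ours is not, and we have no estimate for its motion on sites already visited. We therefore measure time by the number of distinct sites, and compare restarted walks with fresh ones through Lemma \ref{restart}. Backtracking along the old path is ruled out by the barrier argument of Section \ref{knots}.

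The next section sets up the construction used throughout and gives the plan of the proof.

\section{Preliminaries for the proof}\label{prelim}

We write $|x|$ for the $\ell^1$ norm, $\cB(x,\rho)$ for the closed $\ell^1$ ball in $\Z^d$, and $|K|$ for the cardinality of a set. An interval $[s,t]$ of integers has length $t-s$. We fix the exponents
\[a=3000,\qquad D=400a.\]
Unless stated otherwise, constants $C,c>0$ depend on $\theta$ only. The symbol $o(1)$ denotes a quantity bounded by a function of $(\theta,\e)$ that vanishes as $\e\to0$. Hypotheses (E) and (S$_{\theta,\e}$) are always in force, and $\e$ is taken small in terms of $\theta$. Note that (S$_{\theta,\e}$) forces $2d\ge\theta/\e$.

We generate the walk from stacks of instructions, as in \cite{DF}, but hand out the stacks in the order in which sites are discovered. Let $(U_m)_{m\in\Z}$ be i.i.d.\ under $\bP$. The stack $U_m$ is made by drawing a probability vector with the law of $\w_0$ and then an infinite sequence of independent steps from that vector. Its first entry $\eta_m$ has law $\bar\pi$. Put $\cF_j=\sigma\{U_m:m<j\}$. We refer to the indices $m$ as {\sl labels}, and call $m$ {\sl light} if $\bar\pi(\eta_m)\le\e$. Thus
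\begin{equation}\label{light}
\bP\{m\text{ is light}\}\ge\theta,\qquad \bP\{m\text{ is light},\ \eta_m=e\}\le\e\quad\text{for all }e.
\end{equation}

For $s\in\Z$ define a walk $X^s$ as follows. It starts at $0$, which receives label $s$. Each site visited for the first time receives the next unused label. On its $i$th visit to the site with label $m$, the walk takes the $i$th step in $U_m$. By (E) it discovers infinitely many sites. Since the environment is i.i.d., each $X^s$ has law $P_0$.

For $t\ge s$ let $Y^s_t$ be the site with label $t$, let $T^s_t$ be the time of its discovery, and let $K^s_t=\{Y^s_i:s\le i<t\}$. The path up to time $T^s_t$ is a function of $U_s,\dots,U_{t-1}$, and $|Y^s_t|\le t-s$. We omit the superscript when $s=0$. From time $T^s_c$ on, $X^s$ follows $Y^s_c+X^c$ until the latter enters $K^s_c$.

Say that $c\in[s,t]$ is a {\sl cut} of $[s,t]$ if $X^s$ does not visit $K^s_c$ between times $T^s_c$ and $T^s_t$. By the preceding remark this is equivalent to
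\begin{equation}\label{cut}
Y^s_c+Y^c_j\notin K^s_c\qquad\text{for all }c\le j\le t.
\end{equation}
The endpoints are always cuts. If $c$ is a cut of $[s,t]$, then
\begin{equation}\label{add}
Y^s_j=Y^s_c+Y^c_j\quad\text{and}\quad T^s_j=T^s_c+T^c_j\qquad\text{for }c\le j\le t,
\end{equation}
and the cuts of $[s,t]$ are exactly the cuts of $[s,c]$ together with the cuts of $[c,t]$.

An interval of positive length is a {\sl knot} if its endpoints are its only cuts. Two consecutive cuts of any interval bound a knot. Hence a label in $[s,t]$ is a cut of $[s,t]$ unless it is interior to a knot contained in $[s,t]$.

A label $c$ is {\sl $\ell$-free} if it is interior to no knot of length at most $\ell$. This event depends only on the $U_m$ with $|m-c|<\ell$. An interval is {\sl $\ell$-clean} if it contains no knot of length greater than $\ell$. In an $\ell$-clean interval every $\ell$-free label is a cut, and consecutive cuts are at most $\ell$ apart.

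\begin{lemma}\label{short}
For $s<c<t$,
\[\bP\{c-1\text{ is light and $c$ is not a cut of }[s,t]\}\le(t-s)^2\e.\]
\end{lemma}

\begin{proof}
Suppose $Y^s_{c-1}+\eta_{c-1}+Y^c_j\ne Y^s_i$ whenever $s\le i<c\le j\le t$. The case $j=c$ shows that $Y^s_c=Y^s_{c-1}+\eta_{c-1}$, and then \eqref{cut} holds. There are at most $(t-s)^2$ pairs $(i,j)$. Each excludes one value of $\eta_{c-1}$, and that value is independent of $U_{c-1}$. Apply \eqref{light}.
\end{proof}

Let $q_k=\bP\{[0,k]\text{ is a knot}\}$. Lemma \ref{short} gives
\begin{equation}\label{base}
q_k\le(1-\theta)^{k-1}+k^3\e.
\end{equation}
Fix $k_0=k_0(\theta)\ge2$ such that $(1-\theta)^{k-1}\le\frac12k^{-a}$ for all $k\ge k_0$. Theorem \ref{main} rests on the next estimate.

\begin{theorem}\label{knotthm}
If $\e$ is small enough in terms of $\theta$, then $q_k\le k^{-a}$ for all $k\ge k_0$.
\end{theorem}

It is proved by induction, the hypothesis at stage $n$ being
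\begin{equation}\tag{H$_n$}
q_k\le k^{-a}\qquad\text{for }k_0\le k<n.
\end{equation}
The rest of the paper proceeds in four stages.

\smallskip

(i) Section \ref{basic} shows that under (H$_n$) the displacement across a clean interval is spread out, with an exponent much larger than $a$.

(ii) Section \ref{escape} bounds from below the total chance that the walk has to leave its past, whatever the order in which it discovers sites.

(iii) Section \ref{knots} closes the induction. In a long knot the walk must travel back along a clean stretch of its own path. On the way it is forced to make many long excursions from its past, and it is unlikely that all of them return.

(iv) Sections \ref{averaged} and \ref{quenched} deduce Theorem \ref{main}. Only here is (UE) used. The bound on traps that this stage needs is in the Appendix.

\section{Basic estimates under the induction hypothesis}\label{basic}

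Throughout this section (H$_n$) is assumed. All bounds are uniform in $n$. Put $k_1=\lceil\e^{-1/100}\rceil$, which we may take to exceed $k_0$.

\begin{lemma}\label{free}
For $\ell<n$ and any label $c$,
\[\bP\{c-1\text{ is light and $c$ is not $\ell$-free}\}=o(1).\]
\end{lemma}

\begin{proof}
Fewer than $k$ intervals of length $k$ have $c$ in their interior. By Lemma \ref{short} and (H$_n$), the probability is at most $\sum_{k\le k_1}k^3\e+\sum_{k>k_1}k^{1-a}$.
\end{proof}

\begin{lemma}\label{spread}
For $1\le\ell<n$, $j\ge1$, $r\ge1$ and $x\in\Z^d$,
\[\bP\{|Y_j-x|\le r,\ [0,j]\text{ is $\ell$-clean}\}\le C(r^2\ell/j)^{D/2}.\]
\end{lemma}

\begin{proof}
We may assume $j\ge9\ell$. Put $\beta=\theta/(4D+4)$. Start from the steps with $\bar\pi(e)\le\e$, and from each opposite pair among them keep only the more probable one. Mass at least $\theta/2$ remains. If $\e\le\beta$, a greedy grouping of the remaining steps gives disjoint sets $\cE_0,\dots,\cE_D$, each of mass at least $\beta$. Let $\Pi:\Z^d\to\Z^D$ be the linear map that sends $\cE_k$ to the $k$th basis vector for $1\le k\le D$, and sends $\cE_0$ and all unused axes to $0$. Then $|\Pi y|\le|y|$.

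Let $b_i=3\ell i$ for $1\le i\le J=\lfloor j/(3\ell)\rfloor-1$. Let $A_i$ be the event that $b_i$ and $b_i+1$ are $\ell$-free, and let $\cG$ be generated by all stacks other than the $U_{b_i}$. Call $i$ {\sl good} if
\[\bP(A_i\cap\{\eta_{b_i}\in\cE_k\}\mid\cG)\ge\beta/2\qquad\text{for }0\le k\le D.\]
If $i$ is not good, then $\bP(A_i^c\cap\{b_i\text{ is light}\}\mid\cG)\ge\beta/2$. So by Lemma \ref{free}
\[\bP\{b_i-1\text{ is light},\ i\text{ is not good}\}
\le\frac2\beta\,\bP\bigl(A_i^c\cap\{b_i-1,\,b_i\text{ are light}\}\bigr)=o(1),\]
and $i$ is good with probability at least $\theta/2$. Let $I$ be the set of good $i$ for which $A_i$ occurs. The events $\{i\in I\}$ depend on disjoint sets of stacks and have probability at least $\theta\beta/4$. Hence $|I|\ge cJ$ except with probability $e^{-cJ}$.

Now condition on $\cG$, on $I$, and on the $U_{b_i}$ with $i\notin I$. Given $\cG$, the event $\{i\in I\}$ involves $U_{b_i}$ alone. Therefore the steps $\eta_{b_i}$, $i\in I$, remain independent, and each falls in every $\cE_k$ with probability at least $\beta/2$. The conditional characteristic function $\varphi_i$ of $\Pi\eta_{b_i}$ thus satisfies
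\[|\varphi_i(\xi)|^2\le1-\tfrac12\beta^2\sum_{k=1}^D(1-\cos\xi_k).\]
By Fourier inversion, the atoms of $\sum_{i\in I}\Pi\eta_{b_i}$ are at most $C|I|^{-D/2}$.

If $[0,j]$ is $\ell$-clean, then $b_i$ and $b_i+1$ are cuts of it for every $i\in I$. By \eqref{add} we then have $Y_j=Z+\sum_{i\in I}\eta_{b_i}$. Here $Z$ is the sum of the $Y^s_t$ over the intervals $[s,t]$ that lie between the intervals $[b_i,b_i+1]$, $i\in I$, and at the two ends of $[0,j]$. The vector $Z$ is fixed by the conditioning. Since $\Pi\cB(x,r)$ has at most $(3r)^D$ points, the lemma follows.
\end{proof}

\begin{lemma}\label{ball}
Let $s\le i<i'$ with $i'-s<n$, and put $j=i'-i$. Then for all $x$,
\[\bP\{|Y^s_{i'}-Y^s_i-x|\le j^{1/8}\}\le Cj^{-1000}.\]
\end{lemma}

\begin{proof}
Let $\ell=\lfloor\sqrt j\rfloor$. We may assume $\ell\ge k_0$. The probability that a knot with length in $(\ell,n)$ meets $[i,i']$ is at most
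\begin{equation}\label{longknot}
\sum_{k>\ell}(j+k+1)k^{-a}\le Cj^{-1000}.
\end{equation}
If there is no such knot, then $[s,i']$ has a cut $c\in[i,i+\ell]$, the interval $[c,i']$ is $\ell$-clean, and $Y^s_{i'}-Y^s_i=(Y^s_c-Y^s_i)+Y^c_{i'}$. For each fixed $c$ the first term is $\cF_c$-measurable. Lemma \ref{spread} and a sum over $c$ bound this case by $C\ell j^{-D/8}$.
\end{proof}

For a finite set $K$ and a site $z$, define the escape probability of a fresh walk by
\[\Es_L(z,K)=\bP\{z+Y_k\notin K\text{ for }0\le k\le L\}.\]
Put $\psi(\rho)=\max\{k_1,(3\rho)^8\}$.

\begin{lemma}\label{thin}
Let $L<n$ and $z\notin K$. If $|K\cap\cB(z,\rho)|\le3\psi(\rho)$ for $1\le\rho\le L$, then $\Es_L(z,K)\ge\theta/2$.
\end{lemma}

\begin{proof}
If $1$ is a cut of $[0,k]$, then $Y_k=\eta_0+Y^1_k$. So Lemma \ref{short} and \eqref{light} give $\bP\{0\text{ is light},\,Y_k=y\}\le2k^2\e$. Use this for $k\le k_1$ and Lemma \ref{ball} for $k>k_1$. Since $|Y_k|\le k$,
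\[\Es_L(z,K)\ge\theta-\sum_{k\le k_1}6\psi(k)k^2\e-C\sum_{k>k_1}\psi(k)k^{-1000}=\theta-o(1).\qedhere\]
\end{proof}

\section{Escape from the past}\label{escape}

After time $T_k$ the walk is not distributed as a fresh walk, because it may reenter sites whose environment is biased by earlier visits. The next lemma limits the discrepancy. It holds for every elliptic i.i.d.\ environment in every dimension. Behind it is the familiar fact, used in \cite{BS,RS07,BerZ}, that two walks in a common environment behave as if their environments were independent until their paths meet.

\begin{lemma}\label{restart}
Let $L\ge1$, and let $\cA$ be a set of paths from $0$ such that membership in $\cA$ is determined by the path up to the discovery of its $(L+1)$st distinct site. Then
\[\sum_{k=0}^{L-1}P_0\{X_{T_k+\,\cdot}-Y_k\in\cA\}\le L^2P_0(\cA).\]
\end{lemma}

\begin{proof}
By additivity we may assume that $\cA$ consists of the paths that begin with one finite path $\gamma$, which ends at the discovery of its $(L+1)$st site. Let $A$ be the set of the $L$ sites from which $\gamma$ makes a step, so that $0\in A$. Let $w_y(\w)$ be the quenched probability that the walk from $y$ begins with $y+\gamma$. By the strong Markov property at the first visit to $y$, the sum in the lemma equals
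\[\sum_y\E\bigl[P^\w_0\{y\in K_L\}\,w_y\bigr]
\le\sum_y\E\bigl[P^\w_0\{K_L\cap(y+A)\ne\emptyset\}\,w_y\bigr].\]
The event $\{K_L\cap(y+A)\ne\emptyset\}$ is decided before the walk takes any step from $y+A$. So its quenched probability depends only on the environment off $y+A$. On the other hand, $w_y$ depends only on the environment on $y+A$ and has mean $P_0(\cA)$. The last sum therefore equals
\[P_0(\cA)\,E_0\bigl|\{x-x':x\in K_L,\ x'\in A\}\bigr|\le L^2P_0(\cA).\qedhere\]
\end{proof}

For an ordinary random walk, a last-exit decomposition relates the increments of capacity to escape probabilities. Lemma \ref{restart} allows a version of that computation for RWRE.

\begin{lemma}\label{cap}
Assume {\rm(H$_n$)} and $2L<n$. Let $z_1,\dots,z_m$ be distinct sites outside a finite set $K$, and put $K(j)=K\cup\{z_1,\dots,z_{j-1}\}$. Then, with $\delta=C(|K|+m)L^{-999}$,
\[\sum_{j=1}^m\Es_L(z_j,K(j))\ge L^{-2}\sum_{i=1}^m\bigl(\Es_L(z_i,K)-\delta\bigr)^+.\]
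\end{lemma}

\begin{proof}
Let $H_i$ be the event that $z_i+Y_k\notin K$ for $k<L$ and $z_i+Y_k\notin K(m+1)$ for $L\le k\le2L$. Lemma \ref{ball} gives $\bP(H_i)\ge\Es_L(z_i,K)-\delta$. Let $\cA_j$ be the set of paths from $0$ whose first $L+1$ distinct sites avoid $K(j)-z_j$. Then $P_0(\cA_j)=\Es_L(z_j,K(j))$.

On $H_i$, let $j$ be the least index such that $z_j=z_i+Y_k$ for some $k<L$. It exists because $Y_0=0$. None of the sites $z_i+Y_0,\dots,z_i+Y_{2L}$ lies in $K(j)$. The path restarted at $T_k$ has visited $L+1$ distinct sites by time $T_{k+L}$, so $X_{T_k+\,\cdot}-Y_k\in\cA_j$. Given the path, the pair $(j,k)$ determines $z_i$. Consequently
\[\sum_i\mathbf 1_{H_i}\le\sum_j\sum_{k<L}\mathbf 1\{X_{T_k+\,\cdot}-Y_k\in\cA_j\}.\]
Take expectations and apply Lemma \ref{restart}.
\end{proof}

\section{Bound on knots}\label{knots}

This section proves the induction step.

\begin{proposition}\label{step}
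There are $n_0$ and $\e_1>0$, depending only on $\theta$, such that for $\e\le\e_1$ and $n\ge n_0$, {\rm(H$_n$)} implies $q_n\le n^{-a}$.
\end{proposition}

Theorem \ref{knotthm} follows, since \eqref{base} gives (H$_{n_0}$) once $\e\le\frac12n_0^{-a-3}$.

Assume (H$_n$), with $n$ large in terms of $\theta$, and set
\[\ell=\lfloor n^{1/100}\rfloor,\qquad R=\ell^4.\]
In this section ``clean'' means $\ell$-clean. We first describe places on the path that are hard to cross backward. For a label $b$ write $b^\pm=b\pm2R$ and $Z_i=Y^{b^-}_i$. Call $b$ a {\sl barrier} if the following hold.
\begin{enumerate}
\item[(B1)] The labels $b^-$, $b$ and $b+1$ are $\ell$-free.
\item[(B2)] The first entry of $U_b$ that differs from $\eta_b$ is not $Z_{b-1}-Z_b$.
\item[(B3)] For $b^-\le i\le b\le i'\le b^+$, we have $|Z_{i'}-Z_i|\ge2$ if $i'-i\ge2$, and $|Z_{i'}-Z_i|>(i'-i)^{1/8}$ if $i'-i>k_1$.
\end{enumerate}
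This event depends only on the $U_m$ with $|m-b|<3R$.

\begin{lemma}\label{barrier}
A given label $b$ is a barrier with probability at least $\theta^3/2$.
\end{lemma}

\begin{proof}
With probability at least $\theta^3$ the labels $b^--1$, $b-1$ and $b$ are light. From this event we remove the following five parts.
\begin{itemize}
\item $[b^-,b^+]$ is not clean. This has probability at most $CR\ell^{1-a}$.
\item (B1) fails. This has probability $o(1)$ by Lemma \ref{free}.
\item $|Z_{i'}-Z_i|\le(i'-i)^{1/8}$ for some $i\in[b^-,b]$ and $i'\in[b-1,b^+]$ with $i'-i>k_1$. By Lemma \ref{ball} this has probability at most $C\sum_{j>k_1}j^{-999}=o(1)$.
\item $Z_{b-1}+\eta_{b-1}=Z_i$ for some $i$ with $0<b-1-i\le k_1$. This has probability at most $k_1\e$.
\item The first entry of $U_b$ that differs from $\eta_b$ equals $-\eta_{b-1}$. This has probability at most $\e$.
\end{itemize}
On what remains, $Z_{b-1}+\eta_{b-1}$ is a new site, so it is $Z_b$ and (B2) holds. Also $b$ and $b+1$ are cuts of $[b^-,b^+]$. Only the pairs in (B3) with $2\le i'-i\le k_1$ are left. For these,
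\[Z_{i'}-Z_i=\begin{cases}
(Z_{b-1}-Z_i+Y^{b+1}_{i'})+\eta_{b-1}+\eta_b,&i<b<i',\\
(Z_{b-1}-Z_i)+\eta_{b-1},&i'=b,\\
Y^{b+1}_{i'}+\eta_b,&i=b.\end{cases}\]
In each line the first term $w$ is independent of $(\eta_{b-1},\eta_b)$, and $w\ne0$ in the last two lines. Suppose the sum has norm at most $1$. Then $|w|\le3$, and one of the added steps is parallel either to the other added step or to an axis on which $w$ is nonzero. By \eqref{light} this has probability at most $C\e$ for each pair, and $Ck_1^2\e=o(1)$ in total.
\end{proof}

We now follow the walk $X=X^0$. Call $j\ge0$ a {\sl departure} if it is a cut of $[0,j+\ell]$. By \eqref{cut},
\[p_j:=\bP\{j\text{ is a departure}\mid\cF_j\}=\Es_\ell(Y_j,K_j).\]
Call $[j,t]\subset[0,n]$ a {\sl fault} if $\ell<t-j<n$ and either $[j,t]$ is a knot or $Y_j+Y^j_t\in K_j$. From \eqref{cut} we see that for $1\le j\le t\le n$,
\begin{equation}\label{fail}
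\text{if $j$ is a departure but not a cut of $[0,t]$, then $[j,t]$ contains a fault.}
\end{equation}

\begin{lemma}\label{goodevent}
With probability at least $1-n^{-a}$ all of the following hold.
\begin{enumerate}
\item[{\rm(G1)}] There do not exist $a+1$ faults with disjoint interiors.
\item[{\rm(G2)}] Every interval $I\subset[0,n]$ contains at least $\frac12\sum_{j\in I}p_j-\ell^2$ departures.
\item[{\rm(G3)}] Every interval of length $\ell^6$ in $[0,n]$ contains a barrier.
\item[{\rm(G4)}] Suppose $0\le i\le c<c'\le i'\le n$, both $c$ and $c'$ are cuts of $[0,i']$, and $[c,c']$ is clean with length at least $R$. Then $|Y_{i'}-Y_i|>3\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Whether $[j,t]$ is a fault is $\cF_t$-measurable. By (H$_n$) and Lemma \ref{ball}, its probability given $\cF_j$ is at most $\ell^{-a}+Cn\ell^{-1000}\le n^{-4}$. There are at most $n^2$ such intervals. By successive conditioning, (G1) fails with probability at most $n^{-2(a+1)}$.

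Let $\chi_j$ be the indicator that $j$ is a departure. It is $\cF_{j+\ell}$-measurable, and $\bE[e^{p_j/2-\chi_j}\mid\cF_j]\le1$. So the sum of $p_j/2-\chi_j$ over one residue class modulo $\ell$ in $I$ exceeds $\ell$ with probability at most $e^{-\ell}$. Thus (G2) fails with probability at most $Cn^2\ell e^{-\ell}$.

Labels $6R$ apart are barriers independently. By Lemma \ref{barrier}, (G3) fails with probability at most $Cne^{-c\ell^2}$.

In the situation of (G4), $Y_{i'}-Y_i=(Y_c-Y_i)+Y^c_{c'}+Y^{c'}_{i'}$. For fixed indices, the first and last terms are independent of $U_c,\dots,U_{c'-1}$. By Lemma \ref{spread}, (G4) fails with probability at most $Cn^4\ell^{-D/2}\le Cn^{4-2a}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
Suppose that (G1)--(G4) hold and that $[0,n]$ is a knot. We derive a contradiction. Lemma \ref{cap} will be used with $L=\ell$ and $|K|+m\le n$, so that $\delta\le\theta/4$.

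\smallskip

{\bf Step 1: a clean stretch.} Lemma \ref{cap}, applied with $K=\emptyset$ to the sites $Y_j$ with $j\le n/2$, gives $\sum_{j\le n/2}p_j\ge n/(4\ell^2)$. By (G2) there are more than $(a+1)\ell^{20}$ departures in $[1,n/2]$. Choose $a+1$ of them at mutual distances at least $\ell^{20}$. By (G1), one of them, say $s$, is such that $[s,u]$ contains no fault, where $u=s+\ell^{20}$. Then $[s,u]$ is clean, and by \eqref{fail} $s$ is a cut of $[0,u]$.

Let $M=(a+1)\ell^5$. By (G3) choose barriers $b_0>b_1>\dots>b_M$ in $[s+2R,u-2R]$, at mutual distances at least $2R$. By (B1), the labels $b_k^-$, $b_k$ and $b_k+1$ are cuts of $[s,u]$, and hence of $[0,u]$. But $b_k$ is not a cut of $[0,n]$. So the first time $\sigma_k$ after $T_u$ at which $X$ visits $K_{b_k}$ is less than $T_n$. Let $t_k$ be the first label assigned after time $\sigma_k$. Then $\sigma_0\le\dots\le\sigma_M$ and $u<t_0\le\dots\le t_M\le n$.

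\smallskip

{\bf Step 2: crossing one barrier.} We claim that
\begin{equation}\label{cross}
\sum_{t_{k-1}\le j<t_k}p_j\ge\frac{\theta}{4\ell^2}\qquad\text{for }1\le k\le M.
\end{equation}
Write $b=b_k$, and let $K=K_{t_{k-1}}$ be the range at time $\sigma_{k-1}$. For $0\le i\le b\le i'<t_{k-1}$ and $1\le\rho\le\ell$ we have
\begin{equation}\label{sep}
\begin{aligned}
|Y_{i'}-Y_i|&\ge2&&\text{if }i'-i\ge2,\\
|Y_{i'}-Y_i|&>3\rho&&\text{if }i'-i>\psi(\rho).
\end{aligned}
\end{equation}
Indeed, if $i,i'\in[b^-,b^+]$, this follows from (B3), because $b^-$ is a cut of $[0,u]$. For the other pairs, the definition of $\sigma_{k-1}$ shows that any cut $c\le b_{k-1}$ of $[0,u]$ is a cut of $[0,i']$ whenever $c\le i'<t_{k-1}$. If $i<b^-$, apply (G4) with $c=b^-$ and $c'=b$. If $i'>b^+$, apply it with $c=b$ and a cut $c'\in[b+R,b^+]$ of the clean interval $[s,u]$. This proves \eqref{sep}.

Split $K\setminus\{Y_b\}$ into the set $K^-$ of sites with labels below $b$ and the set $K^+$ of sites with labels above $b$. Put
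\[f(z)=\dist(z,K^-)-\dist(z,K^+).\]
By \eqref{sep}, $f\ge2$ on $K^+$ and $f\le-2$ on $K^-$. Also $f$ changes by at most $2$ in one step. The walk is in $K^+$ at time $\sigma_{k-1}-1$ and in $K^-$ at time $\sigma_k$. We show that by time $\sigma_k$ it visits a site $z\notin K$ with $|f(z)|\le1$. There are two cases.

Suppose first that before time $\sigma_k$ the walk leaves $Y_b$ by a step other than $\eta_b$. Let $z$ be the endpoint of the first such step. Then $z\ne Y_{b+1}=Y_b+\eta_b$, and $z\ne Y_{b-1}$ by (B2). By \eqref{sep}, $Y_b$ has no other neighbors in $K$, so $z\notin K$. Since $Y_b$ has a neighbor in each of $K^\pm$, both distances in $f(z)$ are $1$ or $2$.

Otherwise every visit to $Y_b$ before $\sigma_k$ is followed by a step into $K^+$. So the part of the path between its last visit to $K^+$ before $\sigma_k$ and time $\sigma_k$ avoids $Y_b$. Let $z$ be the first site on this part with $f(z)\le1$. Then $f(z)\ge0$, and so $z\notin K$.

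In both cases $z=Y_j$ for some $t_{k-1}\le j<t_k$. Next we check that $K$ is thin around $z$. Let $1\le\rho\le\ell$, and suppose $Y_i\in K^\pm$ lies within distance $\rho$ of $z$. Since $|f(z)|\le1$, some point of $K^\mp$ lies within $\rho+1$ of $z$, hence within $3\rho$ of $Y_i$. By \eqref{sep}, $|i-b|\le\psi(\rho)$. Therefore $|K\cap\cB(z,\rho)|\le3\psi(\rho)$, and Lemma \ref{thin} gives $\Es_\ell(z,K)\ge\theta/2$. Lemma \ref{cap}, applied to $K$ and the sites $Y_{t_{k-1}},\dots,Y_{t_k-1}$, now gives \eqref{cross}.

\smallskip

{\bf Step 3: too many faults.} For $0\le i\le a$ let $k'=i\ell^5$ and $k''=(i+1)\ell^5$. By \eqref{cross}, the sum of the $p_j$ over $t_{k'}\le j<t_{k''}$ is at least $\theta\ell^3/4$, which exceeds $2\ell^2$. By (G2) one of these $j$ is a departure. At time $\sigma_{k''}$, which lies between $T_j$ and $T_{t_{k''}}$, the walk is in $K_{b_{k''}}\subset K_j$. So $j$ is not a cut of $[0,t_{k''}]$, and by \eqref{fail} the interval $[t_{k'},t_{k''}]$ contains a fault. This yields $a+1$ faults with disjoint interiors, contradicting (G1).
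\end{proof}

\section{Cut points and the averaged limit}\label{averaged}

From now on Theorem \ref{knotthm} is available, so the results of Section \ref{basic} hold with $n=\infty$. Call a label {\sl free} if it is interior to no knot at all. A free label is a cut of every interval that contains it.

\begin{lemma}\label{gap}
For $j\ge1$, $\bP\{[0,j]\text{ contains no free label}\}\le Cj^{-1000}$.
\end{lemma}

\begin{proof}
Let $\ell=\lfloor\sqrt j\rfloor$. By Lemma \ref{free}, the multiples of $2\ell$ are $\ell$-free independently, each with probability at least $\theta/2$. So one of them in $[0,j]$ is $\ell$-free, except with probability $e^{-c\sqrt j}$. Knots longer than $\ell$ are handled by \eqref{longknot}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}{\rm(a)}]
The set of free labels is a shift-covariant function of an i.i.d.\ sequence. By Lemma \ref{gap} and the ergodic theorem it has positive density. If $c>0$ is free, then $T_c$ is a cut time of $X$. In particular, the origin is $P_0$-a.s.\ visited only finitely often. Hence the irreducible chain $P^\w_0$ is transient for $\P$-a.e.\ $\w$.
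\end{proof}

For the rest of the paper we assume (UE), and constants may also depend on $d$ and $\kappa$.

Given $\w$, the number $N_x$ of visits to $x$ is dominated by a geometric variable with mean $G^\w(x,x)$, the Green function. By Theorem \ref{green} of the Appendix, $\sup_xE_0N_x^q<\infty$ for all $q$. Since $T_k\le k\max_{|x|\le k}N_x$, we get
\begin{equation}\label{time}
\|T_k\|_q\le C_qk^2
\end{equation}
for $q\ge d$, and hence for all $q$. Define
\[\Gamma_m=\max\{T^s_t:\ s\le m<t,\text{ no free label lies strictly between $s$ and $t$}\}.\]
This sequence is stationary. By Lemma \ref{gap}, \eqref{time} and the Cauchy--Schwarz inequality,
\begin{equation}\label{Gamma}
\bE\,\Gamma_0^4\le C\sum_{k\ge1}k\cdot k^8\cdot k^{-500}<\infty.
\end{equation}

For $s\le m$ consider the increment $\Delta^s_m=(Y^s_{m+1}-Y^s_m,\,T^s_{m+1}-T^s_m)$. By \eqref{add}, both components have norm at most $\Gamma_m$, and $\Delta^s_m$ is the same for all $s$ such that $[s,m]$ contains a free label. Call this common value $\Delta_m=(y_m,\tau_m)$. The sequence $(\Delta_m)$ is stationary and ergodic, and $\Delta_m=\lim_{s\to-\infty}\Delta^s_m$ is $\cF_{m+1}$-measurable. By Lemma \ref{gap} and \eqref{Gamma},
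\begin{equation}\label{approx}
\|\Delta_m-\Delta_m^{m-j}\|_2\le Cj^{-250}.
\end{equation}
Put $\mu=\bE\tau_0\ge1$ and $v=\mu^{-1}\bE y_0$.

\begin{proposition}\label{aclt}
$P_0$-a.s., $X_n/n\to v$ and the cut times have positive lower density. Under $P_0$, $B_n$ converges weakly to a Brownian motion with a positive definite diffusion matrix $\kD$.
\end{proposition}

\begin{proof}
Almost surely $\Delta^0_m=\Delta_m$ for all large $m$. So $T_k/k\to\mu$ and $Y_k/k\to\mu v$. By \eqref{Gamma}, $\max_{0\le m\le k}\Gamma_m/\sqrt k\to0$ a.s. The first two claims follow.

For the invariance principle we use Gordin's decomposition \cite{Gor}. The variables $f_m=y_m-\tau_mv$ are centered, and \eqref{approx} gives $\|\bE[f_m\mid\cF_0]\|_2\le Cm^{-250}$ for $m\ge1$. So $g_m=\sum_{j\ge m}\bE[f_j\mid\cF_m]$ converges in $L^2$, and
\[f_m=\xi_m+g_m-g_{m+1},\]
where $(\xi_m)$ is a stationary ergodic sequence of square integrable martingale differences. Let $\Sigma$ be the covariance matrix of $\xi_0$. By stationarity, $\max_{0\le m\le k}|g_m|/\sqrt k\to0$. The martingale invariance principle \cite[Section 18]{Bil} shows that $k^{-1/2}(Y_{\lfloor kt\rfloor}-T_{\lfloor kt\rfloor}v)$ converges to a Brownian motion with matrix $\Sigma$. For $T_m\le n<T_{m+1}$, the vector $X_n-nv$ is within $2\Gamma_m$ of $Y_m-T_mv$. A time change now gives the convergence of $B_n$, with $\kD=\Sigma/\mu$.

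It remains to show that $\Sigma$ is positive definite. Suppose $w^t\Sigma w=0$. Then
\[w\cdot\sum_{m=-k}^{k-1}f_m=w\cdot(g_{-k}-g_k).\]
Replace $U_0$ by an independent copy, and mark the resulting variables with primes. We have $g_{-k}=g'_{-k}$. Also $g_k-g'_k\to0$ in $L^2$, because $g_0$ can be approximated by functions of finitely many stacks. Thus
\begin{equation}\label{degen}
w\cdot\sum_{m=-k}^{k-1}(f_m-f'_m)\to0\quad\text{in probability.}
\end{equation}
Fix $e\in\cE$. Let $Z_0=0$ and $Z_i=y_{-2}+\dots+y_{-1-i}$ for $i\ge1$. Consider the sites
\[-Z_i\ \ (i\ge0),\qquad\eta_{-1},\qquad\eta_{-1}+e,\qquad\eta_{-1}+e+\eta_1+Y^2_{2+j}\ \ (j\ge0).\]
The four objects $(Z_i)$, $\eta_{-1}$, $\eta_1$ and $(Y^2_{2+j})$ are independent, and none involves $U_0$. By Lemma \ref{ball}, the atoms of $Z_i$ and of $Y^2_{2+i}$ are at most $Ci^{-1000}$, with $C$ depending on $\theta$ only. Together with \eqref{light}, this shows that the probability that $-1$ and $1$ are light and two of the listed sites coincide is at most
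\[C\sum_{i,j\ge0}\min\{\e,(1+i+j)^{-1000}\}=o(1).\]
So with probability at least $\theta^2-o(1)>0$ the sites are distinct, both for $e$ and for $-e$.

On this event suppose also that $\eta_0=e$ and $\eta'_0=-e$, which has positive probability. Start the walk from any negative label that is free in the unprimed configuration. In both configurations, after reaching label $-1$ it takes three steps to new sites and then follows a translate of $X^2$ forever. Hence $f_m=f'_m$ for $m\ne0$, while $f_0-f'_0=2e$. By \eqref{degen}, $w\cdot e=0$. As $e$ was arbitrary, $w=0$.
\end{proof}

\section{From the averaged to the quenched limit}\label{quenched}

Extend paths to real times by linear interpolation, and let $\hat B_n(t)=n^{-1/2}(X_{nt}-ntv)$. This process is uniformly within $2n^{-1/2}$ of $B_n$. Following Bolthausen and Sznitman \cite[Lemma 4.1]{BS}, we bound the variance of quenched expectations. Instead of estimating the intersections of two walks with a common starting point, we first move one of them a logarithmic distance away.

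\begin{lemma}\label{var}
Let $T<\infty$, and let $F:C([0,T],\R^d)\to[-1,1]$ be $1$-Lipschitz in the supremum norm. Then
\[\Var_\P\bigl(E^\w_0F(\hat B_n)\bigr)\le C(\log n)^{-2}.\]
\end{lemma}

\begin{proof}
Let $n$ be large, $N=\lfloor n^{1/4}\rfloor$ and $r=\lfloor\log N/(2\log\kappa^{-1})\rfloor$. For a nearest-neighbor path $x$, let $\Phi(x)$ be the value of $F$ at $t\mapsto n^{-1/2}(x_{nt}-ntv)$. Shifting $x$ by at most $2N$ in time or in space changes $\Phi$ by at most $2N/\sqrt n$. Put
\[\Psi=\Phi(X_{2N+\,\cdot}),\qquad h_t(y)=E^\w_y\Phi(X_{2N-t+\,\cdot})\quad(0\le t\le2N).\]
It suffices to bound the variance of $h_0(0)=E^\w_0\Psi$.

Let $\zeta$ be uniform on $\{0,\dots,N-1\}$, and let $W$ be the position of a simple random walk after $r$ steps. Take both independent of each other and of everything else. Below, $P$ and $E$ average over all the randomness, including $\w$.

Under $P^\w_0$, $h_t(X_t)$ is the martingale of conditional expectations of $\Psi$, and $|\Psi|\le1$. Orthogonality of its increments gives
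\[E|h_{\zeta+r}(X_{\zeta+r})-h_\zeta(X_\zeta)|^2\le r/N.\]
By (UE), every sequence of $r$ steps has quenched probability at least $\kappa^r\ge N^{-1/2}$. Therefore
\[E|h_{\zeta+r}(X_\zeta+W)-h_\zeta(X_\zeta)|^2\le r/\sqrt N.\]
Consequently
\begin{equation}\label{shift}
\E\,h_0(0)^2\le E\,h_\zeta(X_\zeta)^2=E[\Psi\,h_\zeta(X_\zeta)]
\le E[\Psi\,h_{\zeta+r}(X_\zeta+W)]+Cn^{-1/20}.
\end{equation}

The last expectation equals $E[\Psi\,\Phi(X'_{2N-\zeta-r+\,\cdot})]$, where $X'$ is a second walk in $\w$, started at $X_\zeta+W$. Let $\cR=\{Y_m:m\ge0\}$ be the range of $X$. Given $(X,\zeta,W)$, the environment off $\cR$ is i.i.d.\ with its original law. So we can construct a walk $\tilde X$ with law $P_0$, independent of $(X,\zeta,W)$, such that $X'$ equals $X_\zeta+W+\tilde X$ until it hits $\cR$. Hence
\begin{equation}\label{couple}
E[\Psi\,h_{\zeta+r}(X_\zeta+W)]\le(E\Psi)^2+CN/\sqrt n+2P\{X_\zeta+W+\tilde X\text{ hits }\cR\}.
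\end{equation}

By Lemma \ref{ball} and Minkowski's inequality, for $\rho\ge1$,
\[\bigl\|\,|\cR\cap\cB(Y_m,\rho)|\,\bigr\|_2\le\sum_{j\ge0}\bP\{|Y_j-Y_m|\le\rho\}^{1/2}\le C\rho^8.\]
The walk visits $Y_m$ at most $\Gamma_m$ times, so \eqref{Gamma} gives
\[E|\cR\cap\cB(X_\zeta,\rho)|\le\frac1N\sum_{m=0}^{N-1}\bE\bigl[\Gamma_m\,|\cR\cap\cB(Y_m,\rho)|\bigr]\le C\rho^8.\]
Let $\tilde Y_k$ be the successive new sites of $\tilde X$. Then $|W+\tilde Y_k|\le r+k$, and the atoms of $W+\tilde Y_k$ are at most $C\min\{r^{-d/2},k^{-1000}\}$. Since $\e$ is small, $d\ge22$. The hitting probability in \eqref{couple} is therefore at most
\[C\sum_{k\ge0}(r+k)^8\min\{r^{-d/2},k^{-1000}\}\le Cr^{-2}.\]
Together with \eqref{shift} and \eqref{couple}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}{\rm(b)}]
After Proposition \ref{aclt}, only the quenched convergence remains. The bound in Lemma \ref{var} is summable along $n=2^m$. Apply the Borel--Cantelli lemma to a countable convergence determining family of bounded Lipschitz functions. This shows that for $\P$-a.e.\ $\w$, $\hat B_{2^m}$ converges under $P^\w_0$ to the Brownian motion $B$ with matrix $\kD$.

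Fix such an $\w$. For $n=\lambda2^m$ with $\lambda\in[1,2]$, we have $\hat B_n(t)=\lambda^{-1/2}\hat B_{2^m}(\lambda t)$. Along any sequence of $n$ on which $\lambda$ converges, the limit is a Brownian rescaling of $B$, which has the law of $B$. So the whole sequence converges.
\end{proof}

\appendix
\section{A Green function bound}

Let $G^\w(0,0)$ be the quenched expected number of visits to the origin by the walk started there. We assume (UE) and use Lemma \ref{ball} with $n=\infty$. Nothing from Sections \ref{averaged} and \ref{quenched} is needed.

\begin{theorem}\label{green}
For all large integers $r$,
\[\P\{G^\w(0,0)>2r^2\kappa^{-dr}\}\le2^{1-r^2}.\]
In particular, $G^\w(0,0)$ has finite moments of all orders.
\end{theorem}

\begin{proof}
Let $Q=\{-r,\dots,r\}^d$. For $x\in Q\setminus\{0\}$, forcing the walk along a shortest path from $0$ to $x$ gives
\[1/G^\w(0,0)=P^\w_0\{X_n\ne0\text{ for all }n\ge1\}\ge\kappa^{dr}P^\w_x\{X\text{ never hits }0\}.\]
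Start $r^2$ walks at independent uniform points of $Q$, and let them move independently in the same environment. On the event in the theorem, all of them hit $0$ with quenched probability at least $1/2$. So it suffices to show that the averaged probability that all of them hit $0$ is at most $2^{-r^2}$.

Run the walks one after another. Let $\Lambda$ consist of the origin and all sites from which an earlier walk has made a step. Number the distinct sites of the current walk $0,1,2,\dots$ in order of discovery. Halt this walk as soon as it is in $\Lambda$, or as soon as it discovers a site with number $k\ge r$ and norm at most $k^{1/8}$. A walk that is never halted never hits $0$.

Condition on the earlier walks, all of them halted. The second halting rule ensures that
\[|\Lambda\cap\cB(0,\rho)|\le1+r^2(r+\rho^8)\qquad\text{for all }\rho\ge1.\]
The environment off $\Lambda$ is still i.i.d., so until it is halted the current walk has the averaged law. Its site number $k$ has norm at most $dr+k$. By the uniform start and Lemma \ref{ball}, that site has atoms at most $C\min\{r^{-d},k^{-1000}\}$. Using Lemma \ref{ball} also for the second rule, we find that the walk is halted with probability at most
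\[C\sum_{k\ge0}r^2(dr+k)^8\min\{r^{-d},k^{-1000}\}+C\sum_{k\ge r}k^{-1000}.\]
Since $d\ge12$, this is at most $1/2$ for large $r$. Hence all $r^2$ walks are halted with probability at most $2^{-r^2}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BB} E.~Baur and E.~Bolthausen. Exit laws from large balls of (an)isotropic random walks in random environment. \emph{Ann. Probab.} 43 (2015).

\bibitem{BerZ} N.~Berger and O.~Zeitouni. A quenched invariance principle for certain ballistic random walks in i.i.d.\ environments. In \emph{In and Out of Equilibrium 2}, Birkh\"auser, 2008.

\bibitem{Bil} P.~Billingsley. \emph{Convergence of Probability Measures}, second edition. Wiley, 1999.

\bibitem{BS} E.~Bolthausen and A.-S.~Sznitman. On the static and dynamic points of view for certain random walks in random environment. \emph{Methods Appl. Anal.} 9 (2002).

\bibitem{BSZ} E.~Bolthausen, A.-S.~Sznitman and O.~Zeitouni. Cut points and diffusive random walks in random environment. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 39 (2003).

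\bibitem{BolZ} E.~Bolthausen and O.~Zeitouni. Multiscale analysis of exit distributions for random walks in random environments. \emph{Probab. Theory Related Fields} 138 (2007).

\bibitem{BSS} \'E.~Bouchet, C.~Sabot and R.~S.~dos Santos. A quenched functional central limit theorem for random walks in random environments under $(T)_\gamma$. \emph{Stochastic Process. Appl.} 126 (2016).

\bibitem{BK} J.~Bricmont and A.~Kupiainen. Random walks in asymmetric random environments. \emph{Comm. Math. Phys.} 142 (1991).

\bibitem{DF} P.~Diaconis and W.~Fulton. A growth model, a game, an algebra, Lagrange inversion, and characteristic classes. \emph{Rend. Sem. Mat. Univ. Politec. Torino} 49 (1991).

\bibitem{EK} D.~Elboim and G.~Kozma. Once-reinforced random walk in high dimensions. arXiv:2601.17972, 2026.

\bibitem{ES} D.~Elboim and A.~Sly. Infinite cycles in the interchange process in five dimensions. arXiv preprint, 2022.

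\bibitem{Gor} M.~I.~Gordin. The central limit theorem for stationary processes. \emph{Dokl. Akad. Nauk SSSR} 188 (1969).

\bibitem{GZ} X.~Guo and O.~Zeitouni. Quenched invariance principle for random walks in balanced random environment. \emph{Probab. Theory Related Fields} 152 (2012).

\bibitem{Kal} S.~A.~Kalikow. Generalized random walk in a random environment. \emph{Ann. Probab.} 9 (1981).

\bibitem{Law} G.~F.~Lawler. Weak convergence of a random walk in a random environment. \emph{Comm. Math. Phys.} 87 (1982).

\bibitem{OA1} OpenAI. A directional zero--one law under strict ellipticity. Preprint, github.com/openai/math, September 2026.

\bibitem{OA2} OpenAI. Directional transience implies ballisticity. Preprint, github.com/openai/math, September 2026.

\bibitem{RS07} F.~Rassoul-Agha and T.~Sepp\"al\"ainen. Almost sure functional central limit theorem for non-nestling random walk in random environment. arXiv preprint, April 2007.

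\bibitem{RS09} F.~Rassoul-Agha and T.~Sepp\"al\"ainen. Almost sure functional central limit theorem for ballistic random walk in random environment. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 45 (2009).

\bibitem{Sab} C.~Sabot. Random walks in random Dirichlet environment are transient in dimension $d\ge3$. \emph{Probab. Theory Related Fields} 151 (2011).

\bibitem{SZei} A.-S.~Sznitman and O.~Zeitouni. An invariance principle for isotropic diffusions in random environment. \emph{Invent. Math.} 164 (2006).

\bibitem{SZer} A.-S.~Sznitman and M.~Zerner. A law of large numbers for random walks in random environment. \emph{Ann. Probab.} 27 (1999).

\bibitem{Zei} O.~Zeitouni. Random walks in random environments. In \emph{Proceedings of the International Congress of Mathematicians (Beijing, 2002)}, Vol.~III. arXiv:math/0304374.

\end{thebibliography}

\end{document}
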